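\documentclass[11pt]{amsart}
\usepackage[marginratio=1:1,height=620pt,width=400pt]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\e}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{The volume spectrum of Steenrod squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the min-max volumes of cohomology classes of the space of mod 2 $k$-cycles in a compact $n$-manifold. For iterated Steenrod squares of the fundamental class, Guth obtained upper and lower bounds that differ by a factor exponential in the number of squares, with arbitrarily small rate. We close this gap by showing that his upper bound is sharp up to a constant. The same holds for the image of the fundamental class under any Steenrod operation. For every other class of the space of cycles in a ball, we find the min-max volume up to a logarithmic factor. It follows that the number $\mathcal N(L)$ of independent classes detected by cycles of volume at most $L$ satisfies $\log_2\mathcal N(L)\sim\binom nk(\log_2L)^{n-k}/(n-k)!$.
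\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact connected Riemannian manifold of dimension $n$, possibly with boundary. Fix $1\le k\le n-1$ and write $m=n-k$. A cohomology class $\alpha$ of the space of mod 2 $k$-cycles in $M$ has a min-max volume $\V(\alpha)$. This is the infimum of those $L$ for which some family of cycles of volume at most $L$ detects $\alpha$. Gromov \cite{Gromov88,Gromov03} proposed to regard these numbers as a nonlinear spectrum of $M$.

The best understood part of this spectrum consists of the $p$-widths $\V(a^p)$, where $a$ is the fundamental class, of degree $m$. They grow like $p^{m/n}$, by work of Gromov and Guth \cite{Gromov88,Guth}. Marques and Neves \cite{MN} used this to construct minimal hypersurfaces, and Gaspar and Guaraco \cite{GG} proved the corresponding bounds for the Allen--Cahn energy. Weyl laws for the $p$-widths were obtained in \cite{LMN,GL,Staffa}; see also the recent preprint \cite{Weyl26}.

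In codimension $m\ge2$, the powers of $a$ are only a small part of the cohomology. This article is about the remaining classes.

\subsection*{Steenrod towers}
The space of relative $k$-cycles in a ball is an Eilenberg--MacLane space $K(\Z/2,m)$ \cite{Almgren}. Denote its mod 2 cohomology ring by $\cH$. Restricting cycles to a ball in $M$, we view the elements of $\cH$ as classes on the space of cycles in $M$. For $\beta$ of degree $d$, write $\Sq_i\beta=\Sq^{d-i}\beta$, so that $\Sq_0\beta=\beta^2$. For an $m$-tuple $Q=(Q_0,\dots,Q_{m-1})$ of nonnegative integers, define the \emph{tower} $T_Q$ and its \emph{weight} $v(Q)$ by
\[
T_Q=\Sq_0^{Q_0}\Sq_1^{Q_1}\cdots\Sq_{m-1}^{Q_{m-1}}a,
\qquad
v(Q)=\prod_{i=0}^{m-1}2^{\frac{m-i}{n-i}Q_i}.
\]
Here the superscripts denote iteration. Serre \cite{Serre} proved that $\cH$ is the polynomial algebra on the towers with $Q_0=0$. Equivalently, the products of distinct towers form a basis of $\cH$. The towers themselves span the space of all classes obtained from $a$ by Steenrod operations.

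The following is the main result of \cite{Guth} on these classes.

\subsection*{Theorem A} \emph{If $M$ is the unit ball, then for every $\e\in(0,1)$ and every $Q$,
\[
c(n,\e)\prod_{i=0}^{m-1}(2-\e)^{\frac{m-i}{n-i}Q_i}\le\V(T_Q)\le C(n)\,v(Q).
\]}

This leaves two problems: whether $\e$ can be removed, and how large $\V(\alpha)$ is when $\alpha$ is not a tower or a power of $a$. We are not aware of later progress on either.

\subsection*{List of results and organization}
Our main result solves the first problem. It also covers sums of towers, and every $M$.

\subsection*{Theorem 1} \emph{There is $C=C(M)$ such that
\[
C^{-1}v(Q)\le\V(T_Q)\le C\,v(Q)\qquad\text{for every }Q.
\]
More generally, for every nonempty finite set $\mathcal S$ of $m$-tuples,
\[
C^{-1}\min_{Q\in\mathcal S}v(Q)\le\V\Big(\sum_{Q\in\mathcal S}T_Q\Big)\le C\min_{Q\in\mathcal S}v(Q).
\]}

Now let $\alpha\in\cH$ be a nonzero class without constant term, and expand it in Serre's basis. To each product that occurs, assign the largest weight of its factors. Let $L(\alpha)$ be the smallest of the numbers so obtained.

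\subsection*{Theorem 2} \emph{There is $C=C(M)$ such that every such $\alpha$ satisfies
\[
C^{-1}L(\alpha)\le\V(\alpha)\le C\,L(\alpha)\big(\log_2 2L(\alpha)\big)^{m}.
\]}

This determines the growth of the whole spectrum. The classes that vanish on every family of cycles of volume at most $L$ form an ideal of $\cH$. Let $\mathcal N(L)$ be its codimension. When $M$ is a ball, $\mathcal N(L)$ is the dimension of the part of the homology of the space of cycles that is carried by such families.

\subsection*{Theorem 3} \emph{As $L\to\infty$,
\[
\log_2\mathcal N(L)=\binom nk\frac{(\log_2L)^{m}}{m!}+O\big((\log L)^{m-1}\log\log L\big).
\]}

Thus the counting function grows faster than any polynomial as soon as $m\ge2$.

Section \ref{sec:minmax} sets up the min-max problem and reduces lower bounds to a packing problem with parameters. Sections \ref{sec:lower} and \ref{sec:upper} contain the lower and upper bounds. They are combined in Section \ref{sec:proofs}.

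\subsection*{Remark 1}
We follow the scheme of \cite[Sections 4 and 5]{GG}, which goes back to Gromov and Guth. There, the lower bound comes from a Borsuk--Ulam argument that forces one member of a family to be large in many disjoint balls. The upper bound comes from bending and cancelling the level sets of a generic linear function on a cubical complex, with levels given by the roots of a polynomial.

For Steenrod squares the disjoint sets have to move with a parameter, and the topological input is Guth's vanishing lemma \cite{Guth}. If this lemma is iterated with a fixed loss in each round, one gets only $2-\e$. The main new ingredient here is Lemma \ref{lem:packing}, a packing by folded thin plates in which almost no thickness is lost. The losses in successive rounds then have a convergent product.

Several other ingredients are borrowed. Iterated bisection of convex sets is taken from the proof of the waist inequality \cite{Gromov03}. The folding of rectangles by expanding embeddings appears in \cite{GuthWidth}. Bending and cancelling at several scales is Guth's method for the upper bound in Theorem A. We give a version adapted to products of projective spaces, on which Steenrod operations can be computed as in \cite{Serre,Milnor}.

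\subsection*{Remark 2}
We do not determine $\V(\alpha)$ up to a constant for every $\alpha$. For $m\ge2$, some power of the logarithm is necessary in Theorem 2. Indeed, there are $J\ge c(\log L)^{m-1}$ towers with weights in $[L/2,L]$. By Theorem \ref{thm:lower}, applied in $J$ disjoint cubes, and the usual cup product argument, their product has min-max volume at least $cJ^{m/n}L$. The exact order for products of many different towers remains open.

\subsection*{Notation}
Chains and cohomology have coefficients in $\Z/2$. The letters $c$ and $C$ denote positive constants. They depend only on $n$ in Section \ref{sec:lower} and only on $M$ elsewhere.

\medskip
\begin{tabular}{ll}
$\cZ(U)$ & flat $k$-cycles in $\overline U$ relative to $\partial U$, with the flat topology\\
$\M(z)$ & the mass of $z\in\cZ(U)$, counted in the interior\\
$B_r$ & the open ball of radius $r$ about $0$ in $\R^i$\\
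$I_w$ & the interval $(-w,w)$\\
$x_+$ & $\max\{x,0\}$
\end{tabular}

\section{Min-max values and packings}\label{sec:minmax}

\subsection{Spaces of cycles}
We use the following form of Almgren's theorem \cite{Almgren}; see \cite{Guth,GL} for relative cycles mod 2.

\emph{Let $U\subset\R^n$ be bounded, open and convex. Then $\cZ(U)$ is weakly homotopy equivalent to $K(\Z/2,m)$. Its $m$-th homotopy group is generated by the family of all $k$-planes parallel to a given one. The nonzero class $a\in H^m(\cZ(U))$ vanishes on a neighborhood of the zero cycle.}

We identify all the rings $H^*(\cZ(U))$ with $\cH$ by matching the classes $a$.

By an embedding of $U$ we mean a smooth embedding of a neighborhood of $\overline U$. Families of embeddings are continuous in the smooth topology. If $e(\overline U)\subset U'$, then restricting to $e(U)$ and pushing forward by $e^{-1}$ defines an additive map $R_e:\cZ(U')\to\cZ(U)$. This map is Lipschitz for the flat metric, locally uniformly in $e$. For a fixed Lipschitz cycle $z$, the homotopy formula shows that $R_ez$ is continuous in $e$. Since Lipschitz cycles are dense, $R_ez$ is jointly continuous.

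We call $e$ \emph{expanding} if $|de(\xi)|\ge|\xi|$ for all tangent vectors $\xi$. In that case $\M(R_ez)$ is at most the mass of $z$ in $e(U)$.

\begin{lemma}\label{lem:natural}
Let $U,U'$ be bounded convex open sets. Let $e_\theta$ be a family of embeddings with $e_\theta(\overline U)\subset U'$, parametrized by a finite complex $P$. Define $R:P\times\cZ(U')\to\cZ(U)$ by $R(\theta,z)=R_{e_\theta}z$. Then, for every $\beta\in\cH$, the class $R^*\beta$ is the pullback of $\beta$ under the projection to $\cZ(U')$.
\end{lemma}

\begin{proof}
By Serre's theorem it suffices to treat $\beta=a$, and we may assume $P$ connected. Since $\cZ(U')$ is $(m-1)$-connected,
\[
H^m(P\times\cZ(U'))=H^m(P)\oplus H^m(\cZ(U')).
\]
The first component of $R^*a$ vanishes because $R(\theta,0)=0$. Each $e_\theta$ is isotopic to an affine embedding, and affine maps take parallel planes to parallel planes. So the second component is $a$.
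\end{proof}

\subsection{The min-max values}
Fix an embedding $e$ of the unit cube in the interior of $M$. A \emph{family} is a continuous map $F:X\to\cZ(M)$, where $X$ is a finite complex. For $\alpha\in\cH$ we write $F^*\alpha$ for $(R_e\circ F)^*\alpha$. This does not depend on $e$, since any two such embeddings are isotopic up to a reflection of the cube. We set
\[
\V(\alpha)=\inf\Big\{\sup_{x\in X}\M(F(x)):F^*\alpha\neq0\Big\}.
\]
The definition gives
\begin{equation}\label{eq:trivial}
\V(\alpha+\beta)\ge\min\{\V(\alpha),\V(\beta)\},\qquad\V(\alpha\beta)\ge\V(\alpha).
\end{equation}

Mass is only lower semicontinuous, so for lower bounds it is convenient to work with open sets, as in \cite{Guth}. For homogeneous $\beta\in\cH$ of positive degree, let
\[
\Lambda(\beta;U)=\sup\big\{\ell\ge0:\beta\text{ vanishes on an open subset of }\cZ(U)\text{ containing }\{\M\le\ell\}\big\}.
\]
We write $\Lambda(\beta)$ when $U$ is the unit cube. The flat norm is at most the mass, so $\Lambda(a)>0$. Scaling, naturality and restriction to $e$ give, respectively,
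\begin{equation}\label{eq:Lambda}
\Lambda(\beta;sU)=s^k\Lambda(\beta;U),\qquad
\Lambda(\Sq_i\beta;U)\ge\Lambda(\beta;U),\qquad
\V(\beta)\ge c\,\Lambda(\beta).
\end{equation}

\subsection{Packings with parameters}
The next lemma is due to Guth \cite{Guth}. We recall its short proof in the Appendix.

\begin{lemma}\label{lem:vanishing}
Let $X$ be a metric space and $\beta\in H^*(X)$ a homogeneous class. Suppose that the pullback of $\beta$ vanishes on an open set $O\subset S^i\times X$. Then $\Sq_i\beta$ vanishes on the open set
\[
O'=\{x\in X:\text{for every }\theta\in S^i,\ (\theta,x)\in O\text{ or }(-\theta,x)\in O\}.
\]
\end{lemma}

\begin{definition}
An \emph{$(i,d)$-packing} of $U$ into $U'$ is a continuous family of expanding embeddings $e_\theta:U\to U'$, indexed by $\theta\in(S^i)^d$, with the following property. If for some $l$ we have $\theta_j=\theta'_j$ for $j<l$ and $\theta_l=-\theta'_l$, then $e_\theta(U)\cap e_{\theta'}(U)=\emptyset$.
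\end{definition}

\begin{proposition}\label{prop:packing}
Let $U,U'\subset\R^n$ be bounded convex open sets. If there is an $(i,d)$-packing of $U$ into $U'$, then
\[
\Lambda(\Sq_i^d\beta;U')\ge2^d\Lambda(\beta;U).
\]
\end{proposition}

\begin{proof}
By scaling we may replace $U$ with a slightly smaller homothetic copy, so that $e_\theta(\overline U)\subset U'$. Let $0\le\ell<\Lambda(\beta;U)$, and let $O\supset\{\M\le\ell\}$ be an open set on which $\beta$ vanishes. By Lemma \ref{lem:natural}, $\beta$ vanishes on
\[
O_d=\{(\theta,z)\in(S^i)^d\times\cZ(U'):R_{e_\theta}z\in O\}.
\]
Apply Lemma \ref{lem:vanishing} to the variables $\theta_d,\dots,\theta_1$ in turn. We get open sets $O_l\subset(S^i)^l\times\cZ(U')$ on which $\Sq_i^{d-l}\beta$ vanishes.

Suppose $z\notin O_0$. Then there is $\theta_1$ such that neither $(\theta_1,z)$ nor $(-\theta_1,z)$ lies in $O_1$. We repeat the argument for each of these two points, and continue. This produces $2^d$ parameters $\theta$ with $(\theta,z)\notin O_d$, and the corresponding sets $e_\theta(U)$ are pairwise disjoint. The mass of $z$ in each of them exceeds $\ell$. Hence $O_0\supset\{\M\le2^d\ell\}$.
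\end{proof}

The case $d=0$ says that $\Lambda(\beta;U)$ is monotone in $U$.

\section{Lower bound}\label{sec:lower}

In this section we prove the following estimate, which applies to any class.

\begin{theorem}\label{thm:lower}
There is $c=c(n)>0$ such that
\[
\Lambda(\Sq_i^q\beta)\ge c\,2^{\frac{m-i}{n-i}q}\Lambda(\beta)
\]
for all $0\le i<m$, all $q\ge0$ and all homogeneous $\beta\in\cH$ of positive degree. In particular, $\Lambda(T_Q)\ge c\,v(Q)$, with a smaller $c$.
\end{theorem}

The key step takes place in $\R^{i+1}$. A plate of half-thickness $w$ can be sliced into $N$ plates of half-thickness $w/N$. The next lemma says that a thin plate can be packed almost as well, as far as thickness is concerned, while the pieces move through a full $(i,d)$-packing. Their radius does not depend on $N$.

\begin{lemma}\label{lem:packing}
For $i\ge1$ there is $c_1=c_1(i)\in(0,1)$ with the following property. Let $0<\eta\le1/2$, $N=2^d$ and $0<w\le c_1\eta^{3i+3}N^{-2}$. Then there is an $(i,d)$-packing of
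\[
B_{c_1\eta^{i+1}}\times I_{(1-\eta)^2w/N}\qquad\text{into}\qquad B_1\times I_w.
\]
\end{lemma}

We deduce the theorem first and prove the lemma afterwards.

\begin{proof}[Proof of Theorem \ref{thm:lower}]
For $i=0$, choose $2^q$ disjoint cubes of side $c2^{-q/n}$ in the unit cube. They form a $(0,q)$-packing, and Proposition \ref{prop:packing} gives the result.

Let $i\ge1$ and put $U(r,w)=B_r\times(I_w)^{n-i}\subset\R^n$. The product of a packing with an identity map is a packing. We may therefore apply Lemma \ref{lem:packing}, suitably rescaled, in each of the $n-i$ interval directions in turn. Fix an integer $A=A(n)$ such that $\eta^A\le(c_1\eta^{i+1})^{n+3}$ for all $\eta\le1/2$. Proposition \ref{prop:packing} then gives
\begin{equation}\label{eq:round}
\Lambda\big(\Sq_i^{(n-i)d}\beta;U(r,w)\big)\ge2^{(n-i)d}\,\Lambda\big(\beta;U(\eta^Ar,(1-\eta)^22^{-d}w)\big)
\end{equation}
for every $\beta$, provided
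\begin{equation}\label{eq:thin}
w/r\le\eta^A2^{-2d}.
\end{equation}

Let $D=\lfloor q/(n-i)\rfloor$. Write $D=d_1+\dots+d_J$, where $d_j=(A+1)j$ for $j<J$ and $0\le d_J\le(A+1)J$. Starting from $U(1,w_0)$, we apply \eqref{eq:round} $J$ times, with $\eta=2^{-j}$ and $d=d_j$ in the $j$-th round.

A round with $j<J$ multiplies $w/r$ by at most $2^{Aj}2^{-(A+1)j}=2^{-j}$. So $w/r\le w_02^{-j(j-1)/2}$ before the $j$-th round. Fix $w_0=w_0(n)\le1$ such that
\[
w_02^{-j(j-1)/2}\le2^{-(3A+2)j}\qquad\text{for all }j\ge1.
\]
Then \eqref{eq:thin} holds in every round. It also ensures that $w\le r$ after the last one. The final half-thickness is
\[
w=w_02^{-D}\prod_{j=1}^J(1-2^{-j})^2\ge c\,2^{-D},
\]
so the final set contains a cube of side $c2^{-D}$. The initial set lies in a cube of side $2$. Using \eqref{eq:Lambda}, we conclude that
\[
\Lambda(\Sq_i^q\beta)\ge\Lambda(\Sq_i^{(n-i)D}\beta)\ge c\,2^{(n-i)D}2^{-kD}\Lambda(\beta)\ge c\,2^{\frac{m-i}{n-i}q}\Lambda(\beta).
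\]
The last assertion follows by applying this $m$ times, since $\Lambda(a)>0$.
\end{proof}

\subsection{Folding a plate}
We will cut the plate into convex pieces of equal volume. Some of these are much narrower than the small plate, which must then be folded to fit. We begin with folding in one direction.

\begin{lemma}\label{lem:fold1}
There is an absolute constant $C_0\ge4$ with the following property. For $\rho\ge1$ and $0<t\le1/\rho$ there is an expanding embedding
\[
[-1,1]\times[-t,t]\longrightarrow[-C_0/\rho,C_0/\rho]\times[-C_0\rho t,C_0\rho t].
\]
It depends continuously on $(\rho,t)$ and equals $(x,y)\mapsto(\rho x,y)$ for $\rho\le2$.
\end{lemma}

\begin{proof}
Fix a convex arc of curvature at most $1/2$ that joins two horizontal half-lines smoothly in a U-turn. Let $D\ge4$ be the distance between the half-lines. Take the horizontal segments $[-4/\rho,4/\rho]\times\{jDt\}$, $j\in\Z$. Join consecutive ones, alternately on the right and on the left, by copies of the arc scaled by $t$.

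Parametrize the resulting curve $\xi$ by arc length, with $\xi(0)=0$ and $\xi'(0)=(1,0)$. Let $\nu$ be its unit normal, with $\nu(0)=(0,1)$. The normal segments of half-length $t$ are pairwise disjoint, so
\[
(x,y)\longmapsto\xi(\sigma x)+y\,\nu(\sigma x),\qquad\sigma=\min\{\rho,2\},
\]
is an embedding. For $\rho\le2$ only the middle segment is used, and the map is $(\rho x,y)$. For $\rho\ge2$ the two partial derivatives are orthogonal. Their lengths are $2|1-y\kappa|\ge1$ and $1$, since the curvature satisfies $|\kappa|\le1/(2t)$.

The image has horizontal size at most $4/\rho+Ct\le C/\rho$. It passes through at most $C\rho$ turns, so its height is at most $C\rho t$.
\end{proof}

To fold a plate into an ellipsoid, one would like to fold along each principal axis. The axes cannot be chosen continuously. We get around this by distributing the folding ratio among finitely many local frames.

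\begin{lemma}\label{lem:fold}
There is $C_1=C_1(i)\ge1$ with the following property. Fix $t>0$. For each symmetric $i\times i$ matrix $G$ with $0<G\le\mathrm{Id}$ and $t\le(\det G)^2$, there is an expanding embedding
\[
\overline B_1\times[-t,t]\longrightarrow C_1G(\overline B_1)\times\Big[-\frac{C_1t}{\det G},\frac{C_1t}{\det G}\Big].
\]
It depends continuously on $G$ and is the inclusion for $G=\mathrm{Id}$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} \emph{We construct symmetric matrices $\mathrm{Id}=G_0,G_1,\dots,G_J=G$, with $J=J(i)$, such that $G_j$ is obtained from $G_{j-1}$ by dividing the eigenvalue of a unit eigenvector $u_j$ by a number $\rho_j\ge1$. Each $\rho_j$ is continuous in $G$, and $u_j$ is continuous where $\rho_j>1$.}

Let $g_1\ge\dots\ge g_i$ be the eigenvalues of $G$, and put $g_0=1$. Where $g_l<g_{l-1}$, let $E_l$ be the sum of the eigenspaces with eigenvalues at most $g_l$. It has dimension $i-l+1$ and depends continuously on $G$. We obtain $G$ from the identity by contracting $E_l$ by the ratio $g_{l-1}/g_l$, for $l=1,\dots,i$ in this order. Before the $l$-th contraction, the current matrix is scalar on $E_l$.

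Cover the Grassmannian of $(i-l+1)$-planes by finitely many open sets carrying continuous orthonormal frames, and let $\{\varphi_b\}$ be a subordinate partition of unity. For each $b$ in turn, contract the vectors of the $b$-th frame of $E_l$, one at a time, by the ratio $(g_{l-1}/g_l)^{\varphi_b(E_l)}$. Where $g_l=g_{l-1}$ we take this ratio to be $1$. After each $b$ the matrix is again scalar on $E_l$, so every vector we contract is an eigenvector. This gives the required sequence.

\textbf{Step 2.} \emph{We fold once for each $j$.}

Put $C_2=C_0+1$ and $t_j=C_0^jt/\det G_j$. Suppose that after $j-1$ steps the image lies in
\[
C_2^{j-1}G_{j-1}(\overline B_1)\times[-t_{j-1},t_{j-1}].
\]
If $\rho_j=1$ we do nothing. Otherwise let $\lambda$ be the eigenvalue of $G_{j-1}$ on $u_j$, and let $b=C_2^{j-1}\lambda$. Since $\lambda/\rho_j$ is an eigenvalue of $G_j$, it is at least $\det G$. Hence
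\[
t_{j-1}\le C_0^{j-1}t/\det G\le C_0^{j-1}\det G\le b/\rho_j.
\]
We can therefore apply Lemma \ref{lem:fold1} with ratio $\rho_j$, rescaled by $b$, in the plane spanned by $u_j$ and the vertical direction. We use the identity in the orthogonal directions. The new image lies in $C_2^jG_j(\overline B_1)\times[-t_j,t_j]$.

For $\rho_j\le2$ this step is a linear stretch by $\rho_j$ along $u_j$. It tends to the identity as $\rho_j\to1$, however $u_j$ behaves. So the composition of the $J$ steps is continuous in $G$, and we may take $C_1=C_2^J$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:packing}}
We first work in $\Omega=\overline B_1\times[-\frac12,\frac12]$, with vertical unit vector $\mathbf e$.

\medskip
\noindent\textbf{Step 1.} \emph{Bisection.}
Given $\theta\in(S^i)^d$, bisect the volume of $\Omega$ by a hyperplane normal to $\theta_1$, and keep the half into which $\theta_1$ points. Bisect this half in the same way using $\theta_2$, and so on. The result is a convex body $K=K_\theta$ of volume $|B_1|/N$, depending continuously on $\theta$. The interiors of these bodies have the disjointness property required of a packing.

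\medskip
\noindent\textbf{Step 2.} \emph{Each piece contains a sheared cylinder of almost full thickness.}
The projection of $K$ lies in $\overline B_1$. So $K$ contains a vertical segment $[x_0,x_0+\mathbf e/N]$. By convexity, the body
\[
K'=K\cap\big(K-(1-\eta)\mathbf e/N\big)
\]
contains $(1-\eta)x_0+\eta K$. Thus $K'$ has volume at least $\eta^{i+1}|B_1|/N$. Having nonempty interior, it depends continuously on $\theta$, and so does its John ellipsoid. This ellipsoid can be written uniquely as
\[
\{x_1+(Gx,\ s\cdot x+hy):|x|^2+y^2\le1\},
\]
with $G$ symmetric and positive definite, $s\in\R^i$ and $h>0$. Since it lies in $\Omega$, we have $G\le\mathrm{Id}$ and $|s|,h\le1/2$. By John's theorem there is $c_0=c_0(i)\le1$ such that
\begin{equation}\label{eq:john}
h\det G\ge\mu:=c_0\eta^{i+1}/N.
\end{equation}
In particular, $\det G$ and all eigenvalues of $G$ are at least $\mu$.

The body $K$ contains the ellipsoid and its vertical translates by amounts up to $(1-\eta)/N$. Now multiply the vertical coordinate by $2w$, so that $\Omega$ becomes the closure of $B_1\times I_w$. Put $t=(1-\eta)w/N$. The interior of the rescaled piece contains a translate of the image of
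\begin{equation}\label{eq:cylinder}
G(\overline B_{1/2})\times[-wh-t,\ wh+t]
\end{equation}
under the shear $(x,y)\mapsto(x,y+\sigma\cdot x)$, where $\sigma=2wG^{-1}s$. We have $|\sigma|\le w/\mu$. The translation and the shear depend continuously on $\theta$.

\medskip
\noindent\textbf{Step 3.} \emph{Folding a fixed plate into \eqref{eq:cylinder}.}
Let
\[
\delta=\frac{\mu N}{2C_1^2}=\frac{c_0\eta^{i+1}}{2C_1^2},\qquad\widetilde G=\min\Big\{\mathrm{Id},\frac{G}{2C_1\delta}\Big\},
\]
where the minimum is taken on each eigenvalue. Since $2C_1\delta\le1$, we have $\widetilde G\ge G$. For small $c_1$, the hypothesis on $w$ implies $w\le\delta\mu^2$. Therefore $t/\delta\le(\det\widetilde G)^2$ and $|\sigma|\le\eta$.

Apply Lemma \ref{lem:fold} with the matrix $\widetilde G$, rescaled by $\delta$, to the plate $\overline B_\delta\times[-t,t]$. The horizontal projection of the image lies in $C_1\delta\widetilde G(\overline B_1)\subset G(\overline B_{1/2})$. For the vertical coordinate there are two cases.

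If $\widetilde G=\mathrm{Id}$, the embedding is the inclusion, and $|y|\le t$ on the image.

If $\widetilde G\ne\mathrm{Id}$, then some eigenvalue of $G$ has been divided by $2C_1\delta$, and none has decreased. Hence $\det\widetilde G\ge\det G/(2C_1\delta)$. By \eqref{eq:john}, on the image
\[
|y|\le\frac{C_1t}{\det\widetilde G}\le\frac{2C_1^2\delta\,t\,h}{\mu}=Nth\le wh.
\]
In both cases the image lies in \eqref{eq:cylinder}.

Finally, compose with the shear and the translation from Step 2. The shear multiplies lengths by at least $1-\eta$. Precomposing with the dilation by $(1-\eta)^{-1}$ gives an expanding embedding of $B_{(1-\eta)\delta}\times I_{(1-\eta)t}$ into the interior of the piece. It depends continuously on $\theta$. This is the required packing, once $c_1$ is small enough. \qed

\section{Upper bound}\label{sec:upper}

For a sequence $\bN=(N_1\le\dots\le N_m)$ of positive integers, put $N_0=1$ and
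\begin{equation}\label{eq:weight}
v(\bN)=\prod_{j=1}^m\Big(\frac{N_j}{N_{j-1}}\Big)^{1-\frac{k}{n-j+1}}=\prod_{j=1}^mN_j^{\gamma_j},\qquad\gamma_j=\frac{k}{(n-j)(n-j+1)}.
\end{equation}
Note that $\sum_j\gamma_j=m/n$. Let $X_\bN=\RP^{N_1}\times\dots\times\RP^{N_m}$, and let $t_j\in H^1(X_\bN)$ be the generator coming from the $j$-th factor.

\begin{theorem}\label{thm:upper}
For every $\bN$ there is a family $F_\bN:X_\bN\to\cZ(M)$ such that
\[
F_\bN^*a=t_1\cdots t_m\qquad\text{and}\qquad\sup_{X_\bN}\M\circ F_\bN\le C\,v(\bN).
\]
\end{theorem}

We start from a family of grids of parallel slices. A first homotopy reduces the number of slices, and a second one bends them so t that most of their mass cancels.

\subsection*{Linear slices}
As in \cite[Section 4]{GG}, we identify $M$ with an $n$-dimensional cubical subcomplex $K$ of a unit cube in a Euclidean space, by a piecewise smooth bi-Lipschitz map \cite[Chapter 4]{BP}. Choose an affine map $f=(f_1,\dots,f_m)$ with $f(K)\subset(0,1)^m$, such that all square minors of its linear part are nonzero. For $y\in[0,1]^j$ put
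\[
H_y=\{x\in K:f_1(x)=y_1,\dots,f_j(x)=y_j\}.
\]
This set has dimension at most $n-j$.

For $j=m$, the set $H_y$ meets the $(n-1)$-skeleton of $K$ in dimension at most $k-1$. It therefore defines a relative $k$-cycle that varies continuously with $y$. This cycle is zero when $y\in\partial[0,1]^m$. Inside a small cube in a top cell, the cycles $H_y$ form a family of parallel planes.

Let $Y_j(p)$ be the space of subsets of $(0,1)^j$ with at most $p$ points. It is topologized as a quotient of $([0,1]^j)^p$, in which coinciding points cancel in pairs and boundary points disappear. For $S\in Y_j(p)$, let $S_l$ be the projection of $S$ to the first $l$ coordinates. The map
\[
\Gamma:Y_m(p)\to\cZ(M),\qquad\Gamma(S)=\sum_{y\in S}H_y,
\]
is continuous.

Regard $\RP^N$ as the space of nonzero real polynomials of degree at most $N$, up to scale. Sending a polynomial to its roots of odd multiplicity in $(0,1)$ gives a continuous map $\RP^N\to Y_1(N)$. Taking Cartesian products of the sets of roots, we obtain
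\[
g:X_\bN\to Y_m(N_1\cdots N_m).
\]

\begin{claim}\label{cl:class}
$(\Gamma\circ g)^*a=t_1\cdots t_m$.
\end{claim}

\begin{proof}
The cycle is zero whenever one of the polynomials is constant. So the family factors through the smash product of the projective spaces, whose $H^m$ is generated by $t_1\cdots t_m$. On $(\RP^1)^m$, the family is the composition of a degree one map to $[0,1]^m/\partial[0,1]^m$ with $y\mapsto H_y$. Thus it detects $a$.
\end{proof}

\begin{claim}\label{cl:cellular}
The map $g$ is homotopic to a map $g'$ whose values $S$ satisfy $|S_j|\le jN_j$ for $j=1,\dots,m$.
\end{claim}

\begin{proof}
We use the Fox--Neuwirth cell structure on $Y_j(p)$; see \cite{FN,Milgram}. A cell is specified by listing the points of $S$ lexicographically and recording how many initial coordinates each pair of consecutive points shares. For each $l$ and each point of $S_{l-1}$, the $l$-th coordinates of the points of $S_l$ above it form an increasing list. So the cell is a product of open simplices, of dimension $|S_1|+\dots+|S_j|$. On its boundary points merge or disappear, and no $|S_l|$ increases. Hence upper bounds on the numbers $|S_l|$ define subcomplexes.

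Put $D_j=N_1+\dots+N_j\le jN_j$. We show by induction that the product map on the first $j$ factors is homotopic to one with $|S_l|\le D_l$ for all $l\le j$. This is clear for $j=1$.

Take such a map for $j-1$, and multiply it by the set of roots of the $j$-th polynomial. The result lies in the subcomplex where $|S_l|\le D_l$ for $l<j$. Its domain has dimension $D_j$. By cellular approximation, it can be moved within this subcomplex into the $D_j$-skeleton. There $|S_j|\le D_j$.
\end{proof}

\subsection*{Bending and cancelling}
We say that a semialgebraic set or map has \emph{bounded complexity} if the number and degrees of its defining polynomials are bounded in terms of $K$ only. Bounded unions, intersections and images under such maps preserve this property. We use the following standard fact \cite[Chapter 5]{YC}. A set of bounded complexity, dimension at most $l$ and diameter at most $s$ can be covered by $C(s/s')^l$ balls of radius $s'$, for every $s'\le s$. In particular, its $l$-dimensional measure is at most $Cs^l$.

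\begin{lemma}\label{lem:bend}
Let $K'$ be a subdivision of $K$ into equal cubes, and let $l<n$ and $j\le m$. Let $\Sigma\subset[0,1]^j\times K$ be a compact semialgebraic set whose fibres $\Sigma_y$ have dimension at most $l$. Then there is a Lipschitz map $\Psi:K\to K$ such that:
\begin{enumerate}
\item $\Psi$ maps every face of $K'$ into itself and has bounded complexity on each face;
\item for every $y$, the set $\Psi(\Sigma_y\cap\tau)$ lies in the $l$-skeleton of $K'$ for all but at most $C$ of the $n$-cubes $\tau$ of $K'$.
\end{enumerate}
The constant $C$ does not depend on $K'$ or $\Sigma$.
\end{lemma}

\begin{proof}
Choose a center $p_\sigma$ in the relative interior of each face $\sigma$ of $K'$. Triangulate $K'$ by the simplices $[p_{\sigma_0},\dots,p_{\sigma_r}]$ with $\sigma_0\subsetneq\dots\subsetneq\sigma_r$. Let $\mathcal D$ be the union of the simplices for which every $\sigma_b$ has dimension greater than $l$.

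Fix $y$ and an $n$-cube $\tau$. We claim that $\mathcal D\cap\tau\cap\Sigma_y\neq\emptyset$ is a semialgebraic condition of codimension at least one on the centers of the faces of $\tau$. Consider an open simplex of $\mathcal D$ whose largest face $\sigma$ has dimension $d$. Its barycentric coordinates have at most $d-l-1$ degrees of freedom. With these and the other centers fixed, the corresponding point is an injective affine function of $p_\sigma$. So it lies in $\Sigma_y$ only for $p_\sigma$ in a set of dimension at most $l$. In total, $p_\sigma$ is confined to a set of dimension at most $d-1$, which proves the claim.

Disjoint cubes involve different centers. For fixed $y$, the condition that $\mathcal D\cap\Sigma_y$ meets $j+1$ given pairwise disjoint cubes thus has codimension at least $j+1$. Since $y$ has only $j$ degrees of freedom, we can choose the centers so that this never happens, for any $y$ and any $j+1$ pairwise disjoint cubes.

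Each point of $K$ can be written as $x=(1-u)x'+ux''$, with $x'$ in the $l$-skeleton and $x''\in\mathcal D$. Here $u$ is the sum of the barycentric coordinates of $x$ at vertices of $\mathcal D$. By compactness there is $\e\in(0,1)$ such that, for every $y$, the set $\{u\ge1-\e\}\cap\Sigma_y$ does not meet $j+1$ pairwise disjoint cubes. Each cube touches boundedly many others, so this set meets at most $C$ cubes. Define
\[
\Psi(x)=(1-\varphi(u))x'+\varphi(u)x'',\qquad\varphi(u)=\Big(1-\frac{1-u}{\e}\Big)_+.
\]
This map is Lipschitz and preserves each simplex. It is piecewise rational of bounded degree, and it sends $\{u\le1-\e\}$ to the $l$-skeleton.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Choose scales $1=s_0\ge s_1\ge\dots\ge s_m$ such that $s_{j-1}/s_j$ is a power of $2$ within a factor $2$ of $(N_j/N_{j-1})^{1/(n-j+1)}$. Let $K_j$ be the subdivision of $K$ into cubes of side $s_j$.

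Set $\Phi_0=\mathrm{id}$. Given $\Phi_{j-1}$, let $\Psi_j$ be the map from Lemma \ref{lem:bend} for
\[
K'=K_j,\qquad l=n-j,\qquad\Sigma_y=\Phi_{j-1}(H_y)\quad(y\in[0,1]^j),
\]
and put $\Phi_j=\Psi_j\circ\Phi_{j-1}$. We define
\[
F_\bN=(\Phi_m)_\#\circ\Gamma\circ g'.
\]
The map $\Phi_m$ preserves the faces of $K$, so it is homotopic to the identity by a linear homotopy that preserves $\partial K$. By Claims \ref{cl:class} and \ref{cl:cellular}, $F_\bN^*a=t_1\cdots t_m$.

For any slice $H_y$, the intersection of $\Phi_j(H_y)$ with a cube of $K_j$ has bounded complexity. This follows by induction on $j$. Indeed, the preimage of a cube of $K_j$ under $\Psi_j$ lies in the boundedly many cubes that touch it, and each of these lies in a cube of $K_{j-1}$.

Fix a value $S$ of $g'$, and put $E_0=K$ and $E_j=\bigcup_{y\in S_j}\Phi_j(H_y)$. We claim that
\begin{itemize}
\item[$(*)$] $E_j$ is contained in the union of at most $CN_j$ sets of bounded complexity, dimension at most $n-j$ and diameter at most $Cs_j$.
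\end{itemize}
This is clear for $j=0$. Assume it for $j-1$. Each of the sets covering $E_{j-1}$ meets at most
\[
C(s_{j-1}/s_j)^{n-j+1}\le CN_j/N_{j-1}
\]
cubes of $K_j$. So $E_{j-1}$ meets at most $CN_j$ cubes of $K_j$.

Since $E_j\subset\Psi_j(E_{j-1})$, the set $E_j$ is covered by the $(n-j)$-faces of these cubes together with the exceptional sets $\Psi_j(\Phi_{j-1}(H_y)\cap\tau)$, $y\in S_j$. By Lemma \ref{lem:bend} and Claim \ref{cl:cellular}, there are at most $C|S_j|\le CN_j$ exceptional sets. This proves $(*)$.

The cycle $(\Phi_m)_\#\Gamma(S)$ is rectifiable and supported in $E_m$. Its coefficients lie in $\Z/2$, so its mass is at most the $k$-dimensional measure of $E_m$. By $(*)$ this is at most $CN_ms_m^k$, which is at most $C\,v(\bN)$ by \eqref{eq:weight}.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Towers on products of projective spaces}
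To $Q$ we associate the sequence $\bN(Q)$ given by
\[
N_j(Q)=2^{Q_0+\dots+Q_{j-1}},\qquad j=1,\dots,m.
\]
This is a bijection onto the nondecreasing sequences of $m$ powers of $2$. By \eqref{eq:weight}, $v(\bN(Q))=v(Q)$. For such sequences, define
\[
\Delta_r(\bN)=\sum_{j=1}^m(2^r-N_j)_+,
\]
and write $\bN'\succeq\bN$ if $\Delta_r(\bN')\le\Delta_r(\bN)$ for all $r\ge0$. Since
\begin{equation}\label{eq:Delta}
\Delta_r(\bN)=\sum_{l=1}^r2^{l-1}\,\#\{j:N_j\le2^{l-1}\},
\end{equation}
the numbers $\Delta_r(\bN)$ determine $\bN$. So $\succeq$ is a partial order.

Let $P_Q\in(\Z/2)[t_1,\dots,t_m]$ be the result of applying $\Sq_0^{Q_0}\cdots\Sq_{m-1}^{Q_{m-1}}$ to $t_1\cdots t_m$. Write $t^\bN=t_1^{N_1}\cdots t_m^{N_m}$.

\begin{lemma}\label{lem:triangular}
Let $\bN$ and $\bN'$ be nondecreasing sequences of powers of $2$.
\begin{enumerate}
\item The monomial $t^{\bN(Q)}$ occurs in $P_Q$.
\item If $t^{\bN'}$ occurs in $P_Q$, then $\bN'\succeq\bN(Q)$.
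\item If $\bN'\succeq\bN$, then $v(\bN)\le m\,v(\bN')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $i_l=\#\{j:N_j(Q)\le2^{l-1}\}$. Since $\Sq_ma=a$, we have $T_Q=\Sq_{i_1}\cdots\Sq_{i_q}a$ for every large $q$.

Consider a monomial whose exponents are powers of $2$. By the Cartan formula, $\Sq_i$ sends it to a sum of monomials. Each is obtained by leaving unchanged a set of exponents with sum $i$ and doubling the others. A term of $P_Q$ thus comes from a sequence of exponents with
\[
N^{(q)}_j=1,\qquad N_j^{(l-1)}=2N_j^{(l)}-\sigma_{jl},\qquad\sigma_{jl}\in\{0,N_j^{(l)}\},\qquad\sum_j\sigma_{jl}=i_l.
\]
Let $N'_j=N_j^{(0)}$ be the final exponents. For $r\le q$ we have $N_j'=2^rN_j^{(r)}-\sum_{l\le r}2^{l-1}\sigma_{jl}$, and therefore
\begin{equation}\label{eq:skip}
(2^r-N'_j)_+\le\sum_{l\le r}2^{l-1}\sigma_{jl}.
\end{equation}
Summing over $j$ and using \eqref{eq:Delta} gives (2).

If $\bN'=\bN(Q)$, then equality must hold in \eqref{eq:skip} for all $j$ and $r$. This forces $\sigma_{jl}=1$ when $N_j(Q)\le2^{l-1}$, and $\sigma_{jl}=0$ otherwise. That choice is admissible, so the monomial arises exactly once. This proves (1).

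For (3), fix $j$ and take $2^r=N_j$. Then
\[
j(N_j-N'_j)\le\Delta_r(\bN')\le\Delta_r(\bN)\le(j-1)N_j.
\]
Hence $N_j\le jN'_j$, and \eqref{eq:weight} gives $v(\bN)\le m^{m/n}v(\bN')$.
\end{proof}

\begin{proof}[Proof of Theorem 1]
The lower bound follows from Theorem \ref{thm:lower}, \eqref{eq:Lambda} and \eqref{eq:trivial}.

For the upper bound, let $Q^*\in\mathcal S$ have the smallest weight. Choose $Q\in\mathcal S$ with $\bN(Q)\preceq\bN(Q^*)$ such that $\bN(Q)$ is minimal among the sequences coming from $\mathcal S$. By Lemma \ref{lem:triangular}, the monomial $t^{\bN(Q)}$ occurs in $P_Q$ and in no other $P_{Q'}$ with $Q'\in\mathcal S$. It is the top class of $X_{\bN(Q)}$. So $F_{\bN(Q)}$ detects $\sum_{Q'\in\mathcal S}T_{Q'}$. By Theorem \ref{thm:upper} and Lemma \ref{lem:triangular}(3), the masses in this family are at most $Cv(Q)\le Cm\,v(Q^*)$.
\end{proof}

\subsection{General classes}
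Let $\tau(L)$ be the number of $Q$ with $v(Q)\le L$. This counts the lattice points of a simplex. Since $\prod_{i<m}\frac{m-i}{n-i}=\binom nk^{-1}$, we get
\begin{equation}\label{eq:count}
\tau(L)=\binom nk\frac{(\log_2L)^m}{m!}+O\big((\log L)^{m-1}\big)\qquad\text{as }L\to\infty.
\end{equation}

Let $\mathcal J_L\subset\cH$ be the ideal generated by the towers of weight greater than $L$. The square of a tower is a tower of larger weight. So $\mathcal J_L$ is spanned by those products of distinct towers that have at least one factor of weight greater than $L$. In particular, it has codimension $2^{\tau(L)}$, and $\alpha\notin\mathcal J_{L(\alpha)}$.

\begin{proof}[Proof of Theorem 2]
The lower bound follows from Theorem 1 and \eqref{eq:trivial}.

Put $L=L(\alpha)$. Let $F:X\to\cZ(M)$ be the disjoint union of the families $F_{\bN(Q)}$ with $v(Q)\le mL$. Its masses are at most $CL$. Let $\mathcal P$ be the span of the towers, and let $\mathcal K\subset\mathcal P$ be the kernel of $F^*$ on $\mathcal P$.

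The proof of Theorem 1 shows that $F$ detects every sum of distinct towers containing one of weight at most $L$. Hence $\mathcal K\subset\mathcal J_L$, and $\alpha$ is not in the ideal $(\mathcal K)$. On the other hand, by the lower bound, $\mathcal K$ contains all towers of weight greater than $CL$. So
\[
r:=\dim\mathcal P/\mathcal K\le\tau(CL)\le C(\log_22L)^m.
\]

Choose homogeneous $\beta_1,\dots,\beta_r\in\mathcal P$ representing a basis of $\mathcal P/\mathcal K$. The space $\mathcal P$ generates $\cH$ and is closed under squaring. Therefore $\alpha$ is congruent modulo $(\mathcal K)$ to a nonempty sum of different products of distinct $\beta_j$. After renumbering, let $\beta_1\cdots\beta_s$ be a longest product in this sum, so that $1\le s\le r$. Choose homology classes $h_1,\dots,h_s$ of $X$, of positive degree, with $\langle F^*\beta_j,h_l\rangle=\delta_{jl}$ for all $j\le r$.

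Consider the family
\[
\widehat F:X^s\to\cZ(M),\qquad\widehat F(x_1,\dots,x_s)=F(x_1)+\dots+F(x_s).
\]
The class $a$ is primitive for the addition of cycles in the cube, because that space of cycles is $(m-1)$-connected. Steenrod operations preserve primitive classes. So $\widehat F^*\beta=\sum_l\mathrm{pr}_l^*F^*\beta$ for every $\beta\in\mathcal P$. In particular, $\widehat F^*$ vanishes on $(\mathcal K)$.

We evaluate a product of distinct $\widehat F^*\beta_j$ on $h_1\times\dots\times h_s$. In the expansion of the product, a term can contribute only if each of the $s$ copies of $X$ receives a factor. So products of length less than $s$ give zero. Among the products of length $s$, only $\beta_1\cdots\beta_s$ gives $1$. Hence $\widehat F^*\alpha\ne0$, and $\V(\alpha)\le sCL\le CL(\log_22L)^m$.
\end{proof}

\begin{proof}[Proof of Theorem 3]
By Theorem 1, every family with masses at most $L$ annihilates $\mathcal J_{CL}$. So $\mathcal N(L)\le2^{\tau(CL)}$.

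Let $L'=cL/(\log_2L)^m$, with $c$ small and $L$ large. By Theorem 2, every class outside $\mathcal J_{L'}$ and without constant term is detected by a family with masses at most $L$. A class with a constant term is detected by the zero cycle. So $\mathcal N(L)\ge2^{\tau(L')}$. The theorem now follows from \eqref{eq:count}.
\end{proof}

\appendix
\section{The vanishing lemma}

\begin{proof}[Proof of Lemma \ref{lem:vanishing}]
The set $O'$ is open because $S^i$ is compact. Let $Y=S^i\times X$, let $\pi:Y\to X$ be the projection, and let $d=\deg\beta$. By hypothesis, $\pi^*\beta$ lifts to $H^d(Y,O)$.

Recall Steenrod's external square \cite[Chapter VII]{SE}. It assigns to a class in $H^d(Y,O)$ a class in
\[
H^{2d}_{\Z/2}\big(Y\times Y,\ (O\times Y)\cup(Y\times O)\big),
\]
where $\Z/2$ exchanges the factors, and it is natural for maps of pairs. So the external square of $\pi^*\beta$ vanishes on $(O\times Y)\cup(Y\times O)$.

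Let $\Z/2$ act on $S^i\times O'$ by the antipodal map on $S^i$. The equivariant map
\[
(\theta,x)\longmapsto\big((\theta,x),(-\theta,x)\big)
\]
sends $S^i\times O'$ into $(O\times Y)\cup(Y\times O)$. Hence the external square of $\pi^*\beta$ pulls back to zero in $H^{2d}(\RP^i\times O')$.

The composition of this map with $\pi\times\pi$ is $(\theta,x)\mapsto(x,x)$. By the definition of the Steenrod squares, the same pullback therefore equals
\[
\sum_{j=0}^i\omega^j\times\Sq_j\beta|_{O'},
\]
where $\omega$ generates $H^1(\RP^i)$. Taking the coefficient of $\omega^i$ gives $\Sq_i\beta|_{O'}=0$.
\end{proof}

\end{document}
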